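\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\ow}{\omega}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\step}[2]{\medskip\noindent\textit{\textbf{Step #1.}} \emph{#2}\par}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{\bf\Large Classification and unknottedness of real Lagrangians in rational surfaces}
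\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every antisymplectic involution of a symplectic rational surface with $c_1\cdot[\ow]>0$ is the real structure of a K\"ahler surface, and is determined up to symplectomorphism by its deformation class together with $[\ow]$. This uniqueness fails without positivity. It follows that real Lagrangians in $S^2\times S^2$ or in a blow-up of $\C P^2$ in at most four points, with any symplectic form, are Hamiltonian isotopic whenever they are homologous mod~2. We also show that a symplectic del Pezzo surface is symplectically quasi-simple exactly when its degree is at least five. The proofs use tame inflation, the Atiyah flop, and neck-stretching.
\end{abstract}

\section{Introduction}
A half-dimensional submanifold of a symplectic manifold $(M,\ow)$ is \emph{Lagrangian} if $\ow$ restricts to zero on it. The Hamiltonian version of the \emph{Lagrangian knot problem} asks when one Lagrangian can be moved to another by a Hamiltonian isotopy. In the monotone $S^2\times S^2$ all Lagrangian spheres are equivalent by Hind \cite{Hind}, whereas monotone tori form infinitely many classes by Vianna \cite{Vianna}.

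Symmetry restores some rigidity. An involution $R$ of $M$ is \emph{antisymplectic} if $R^*\ow=-\ow$, and its fixed point set, when nonempty, is a \emph{real Lagrangian}. Two such involutions are \emph{Hamiltonian isotopic} if they are conjugate by a Hamiltonian diffeomorphism. Kim \cite{Kim} proved that the Clifford torus is the only real Lagrangian torus in the monotone $S^2\times S^2$ up to Hamiltonian isotopy. He posed the problem of showing that all symplectic del Pezzo surfaces, that is, closed monotone symplectic 4-manifolds, are \emph{symplectically quasi-simple}. This means that connected real Lagrangians which are diffeomorphic and homologous are Hamiltonian isotopic.

Kim--Moon \cite{KM} showed that the involutions of the monotone $S^2\times S^2$ fixing a sphere form one Hamiltonian class. Recently, Brendel--Kim--Moon \cite{BKM} determined the homological actions and the fixed point sets for toric del Pezzo surfaces. They ask for the Hamiltonian classification, and whether every antisymplectic involution comes from an antiholomorphic one. In the other direction, Ghoneim--Scaduto \cite{GS} found infinitely many Hamiltonian classes of real Klein bottles in the del Pezzo surface of degree four. The closest work to ours is that of Kharlamov--Shevchishin \cite{KS}. They announced, with an outline of proof, that every antisymplectic involution of a rational surface is K\"ahler after a deformation of the symplectic form, and is itself K\"ahler if it admits no equivariant blow-down.

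By a \emph{rational surface} we mean $S^2\times S^2$ or $X_k=\C P^2\#k\overline{\C P}{}^2$ with a symplectic form. Following \cite{LLW2}, we call it \emph{positive} if $c_1\cdot[\ow]>0$. Every symplectic form on $S^2\times S^2$ or on $X_k$ with $k\le9$ is positive. Our main result needs neither monotonicity nor minimality.

\begin{maintheorem}
Let $R$ be an antisymplectic involution of a positive rational surface $(X,\ow)$.
\begin{enumerate}
\item[(i)] There is an $\ow$-compatible integrable complex structure for which $R$ is antiholomorphic. If $b_2(X)\le9$, it can be chosen to make $X$ a del Pezzo surface.
\item[(ii)] Suppose that $\ow'$ is cohomologous to $\ow$ and is joined to $\ow$ by a path of $R$-anti-invariant symplectic forms, whose classes may vary. Then $f^*\ow'=\ow$ for a diffeomorphism $f$ commuting with $R$.
\end{enumerate}
\end{maintheorem}

For small rational surfaces this gives the complete Hamiltonian classification. Kim's theorem is the case of tori in the monotone $S^2\times S^2$.

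\begin{TheoremA}\label{thm:A}
Let $X$ be $S^2\times S^2$ or $X_k$ with $k\le4$, with an arbitrary symplectic form.
\begin{enumerate}
\item[(i)] Two real Lagrangians are Hamiltonian isotopic if and only if they have the same class in $H_2(X;\Z_2)$.
\item[(ii)] Two antisymplectic involutions with fixed points are Hamiltonian isotopic if and only if they induce the same map on $H_2(X;\Z)$.
\item[(iii)] Antisymplectic involutions without fixed points occur only on $S^2\times S^2$ and $X_3$. When they occur, they form exactly three Hamiltonian classes.
\end{enumerate}
\end{TheoremA}

For monotone forms the numbers of Hamiltonian classes are as follows.
\[
\begin{array}{l|cccccc}
 &\C P^2&S^2\times S^2&X_1&X_2&X_3&X_4\\ \hline
\text{antisymplectic involutions}&1&5&1&2&11&26\\
\text{real Lagrangians}&1&2&1&2&8&16
\end{array}
\]
On larger surfaces uniqueness persists up to symplectomorphism, but not up to Hamiltonian isotopy. We write $\Symp_h$ for the group of symplectomorphisms acting trivially on homology.

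\begin{TheoremA}\label{thm:B}
Two antisymplectic involutions of $(X,\ow)$ with nonempty fixed point sets are conjugate by a symplectomorphism in each of the following cases.
\begin{enumerate}
\item[(i)] $X$ is a symplectic del Pezzo surface and the fixed point sets are diffeomorphic.
\item[(ii)] $X$ is a positive rational surface, the fixed point sets are connected, and the involutions induce the same map on $H_2(X;\Z)$.
\end{enumerate}
\end{TheoremA}

\begin{TheoremA}\label{thm:C}
Let $X_k$ be monotone with $5\le k\le8$.
\begin{enumerate}
\item[(i)] The $\Symp_h$-conjugates of any antisymplectic involution form infinitely many Hamiltonian classes.
\item[(ii)] There is a real Lagrangian, diffeomorphic to $T^2$ for $k=5,7$ and to $T^2\#\R P^2$ for $k=6,8$, whose images under $\Symp_h$ form infinitely many Hamiltonian classes.
\end{enumerate}
\end{TheoremA}

Theorems \ref{thm:A} and \ref{thm:C} settle Kim's problem in every degree: \emph{a symplectic del Pezzo surface is symplectically quasi-simple if and only if $c_1^2\ge5$.} By the Main Theorem and the list of real del Pezzo surfaces \cite[Section 17.3]{DIK}, real tori exist precisely in the monotone $S^2\times S^2$, $X_3$, $X_5$ and $X_7$. Each of these contains a unique real torus up to symplectomorphism. It is Hamiltonian unknotted in the first two and knotted in the last two. This answers a question of Brendel \cite{Brendel}.

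Finally, positivity cannot be removed from part (ii) of the Main Theorem.

\begin{TheoremA}\label{thm:D}
There are an involution $R$ of $X_{11}$ and two cohomologous $R$-anti-invariant symplectic forms which are joined by a path of such forms, but are not related by any diffeomorphism commuting with $R$. They satisfy $c_1\cdot[\ow]=-2$, while $[\ow]^2$ can be arbitrarily large.
\end{TheoremA}

To prove the Main Theorem, we deform an anti-invariant almost complex structure to an integrable one and try to keep it tamed by a form in the class $[\ow]$. Positivity allows us to do this by inflating along spheres only, an idea we take from Li--Zhang \cite{LZ}; see also \cite{LLW2}. The only obstacles are then real $(-2)$-spheres. They appear in codimension one, and indeed cohomologous anti-invariant forms need not be equivariantly isotopic, as Smirnov \cite{Smirnov} showed. We cross these walls by the Atiyah flop. This use of the flop is due to Kharlamov--Shevchishin, who outline it for minimal conic bundles. We carry it out for every real $(-2)$-sphere, including those on which $[\ow]$ is negative. The list of minimal models and the surgery along a fixed $S^2$ or $\R P^2$ in Section \ref{sec:main} also appear in \cite{KS}. Since that paper is an announcement, we prove everything that we need from it. The use of cross-ratios and braids in Theorem \ref{thm:C} goes back to Seidel \cite{Seidel}.

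We do not describe all Hamiltonian classes in degree at most four. In particular, we leave the following open.

\begin{problem}
Does the conclusion of Theorem \ref{thm:C}(ii) hold for every real Lagrangian in the monotone $X_k$ with $5\le k\le8$?
\end{problem}

Section \ref{sec:structure} contains the tools. The Main Theorem is proved in Section \ref{sec:main}, and Theorems \ref{thm:A}--\ref{thm:D} in Section \ref{sec:appl}.

\section{Structural results for real rational surfaces}\label{sec:structure}
Let $(X,\ow)$ be a rational surface with canonical class $K=-c_1$ and an antisymplectic involution $R$. We identify $H_2(X)$ with $H^2(X)$ and put $\sigma=-R_*$. This is an isometry fixing $K$ and $[\ow]$. Symplectic forms and almost complex structures are called \emph{real} if they are $R$-anti-invariant. Two triples $(X,\ow,R)$ are \emph{isomorphic} if they are equivariantly symplectomorphic. They are \emph{deformation equivalent} if they become isomorphic after moving one of the forms along a path of real symplectic forms.

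\subsection{Topology of antisymplectic involutions of rational surfaces}
We often use the \emph{light cone lemma}: two classes of positive area and non-negative square pair positively, unless they are proportional and of square zero. A class represented by an embedded symplectic sphere of square $-1$, $0$ or $1$ is called an \emph{exceptional}, \emph{fiber} or \emph{line} class, respectively. We recall the following from \cite{McD90,LL}.
\begin{enumerate}
\item[(F1)] These three sets of classes depend only on $K$, and distinct classes among them pair non-negatively. For every tame $J$, such a class is represented by a stable $J$-curve of genus zero through any $0$, $1$ or $2$ given points, respectively.
\item[(F2)] Every line class $H$ of $X_k$ extends to a \emph{standard basis}, that is, an orthogonal basis $H,E_1,\dots,E_k$ with $E_i$ exceptional and $-K=3H-\sum E_i$. For distinct indices, $H-E_i-E_j$ is exceptional, $H-E_i$ is a fiber class, and $2H-E_i-E_j-E_l$ is a line class.
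\item[(F3)] If $D$ is an embedded symplectic sphere of square $-2$, the reflection $s_D(x)=x+(x\cdot D)D$ is induced by a diffeomorphism and fixes $K$.
\end{enumerate}
Let $\PP$ be the set of classes $a$ of symplectic forms with canonical class $K$ and $K\cdot a<0$. It is open. By (F3), $s_D$ preserves $\PP$ and the three sets in (F1).

\begin{lemma}\label{lem:dual}
If $T\in H_2(X;\R)$ pairs non-negatively with all fiber and line classes, then $T\cdot a\ge0$ for all $a\in\PP$.
\end{lemma}
\begin{proof}
If $b_2\le3$, then $a$ is a positive combination of the two rulings of $S^2\times S^2$, or of $H$ and the $H-E_i$. Let $X=X_k$ with $k\ge3$. It suffices to treat $T+\epsilon a$ for $\epsilon>0$. Only finitely many line classes have $a\cdot H$ below a given bound, so we may assume that $d=T\cdot H\ge0$ is minimal among line classes. Write $T=dH-\sum n_iE_i$ with $n_1\ge\dots\ge n_k$. By (F2), $d\ge n_1$ and $d\ge n_1+n_2+n_3$.

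Put $m_i=\max(n_i,0)$, $m_{k+1}=0$ and $T^+=dH-\sum m_iE_i$. Then $T\cdot a\ge T^+\cdot a$. If $n_3<0$, then
\[
T^+=(d-m_1)H+(m_1-m_2)(H-E_1)+m_2(H-E_1-E_2).
\]
If $n_3\ge0$, then with $M_j=3H-E_1-\dots-E_j$ we have
\begin{align*}
T^+={}&(d-m_1-m_2-m_3)H+(m_1-m_2)(H-E_1)\\
&+(m_2-m_3)(2H-E_1-E_2)+\sum_{j\ge3}(m_j-m_{j+1})M_j.
\end{align*}
All coefficients are non-negative. The class $a$ is positive on all classes that occur, since $a\cdot M_j\ge-K\cdot a>0$.
\end{proof}

For $k\ge3$, a class $\nu H-\sum m_iE_i$ is \emph{reduced} if $m_1\ge\dots\ge m_k\ge0$ and $\nu\ge m_1+m_2+m_3$. Minimizing $a\cdot H$ as above shows that every $a\in\PP$ is reduced in some standard basis.

\begin{lemma}\label{lem:reduced}
If $b$ is reduced and $K\cdot b<0$, then $b^2\ge0$, with equality only if $b$ is a multiple of $H-E_1$.
\end{lemma}
\begin{proof}
For $m_3=0$ this follows from $\nu\ge m_1+m_2$. For $m_3>0$, the inequality $\sum m_i<3\nu$ gives
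\[
b^2>\nu^2-m_1^2-m_2^2-m_3(3\nu-m_1-m_2).
\]
The right side increases with $\nu$, and at $\nu=m_1+m_2+m_3$ it equals $2(m_1m_2-m_3^2)\ge0$.
\end{proof}

\begin{lemma}\label{lem:mmp}
If $(X,\ow)$ is positive, then one of the following holds.
\begin{enumerate}
\item[(a)] Some exceptional class $E$ satisfies $\sigma E=E$ or $E\cdot\sigma E=0$.
\item[(b)] Some fiber class is $\sigma$-invariant.
\item[(c)] The $\sigma$-invariant subspace is $\R K$, and $X$ is $\C P^2$, $S^2\times S^2$, $X_7$ or $X_8$. The fixed point set is $\R P^2$, $S^2$, four spheres, or $\R P^2$ and four spheres, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
On $X_1$ and $X_2$ the classes $E_1$ and $H-E_1-E_2$, respectively, are invariant. On $S^2\times S^2$ the map $\sigma$ fixes or exchanges the rulings.

Let $k\ge3$ and suppose that the invariant subspace is larger than $\R K$. Choose an invariant $a\in\PP\setminus\R K$ and a basis in which it is reduced. Then $b=a+m_kK$ is nonzero, invariant and reduced. Moreover $K\cdot b<0$. For $k\ge9$ this holds because $K^2\le0$, and for $k\le9$ because $b$ is reduced and involves at most eight of the $E_i$. Hence $b^2\ge0$. As $b$ is orthogonal to $E_k+\sigma E_k$, the latter cannot have positive square, so $E_k\cdot\sigma E_k\le1$. If equality holds, smoothing the intersection point shows that $E_k+\sigma E_k$ is a fiber class. Otherwise (a) holds.

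If the invariant subspace is $\R K$, then $K^2>0$ and $\sigma x=-x+2(x\cdot K)K/K^2$. If there is an exceptional class $x$, integrality forces $K^2\in\{1,2\}$. The Lefschetz formula gives $\chi(\Fix R)=b_2(X)$, and the Smith inequality bounds the total $\Z_2$-Betti number of $\Fix R$ by $b_2(X)+2$. Hence $b_1(\Fix R;\Z_2)\le1$, which determines $\Fix R$.
\end{proof}

\subsection{Holomorphic spheres for real almost complex structures}
Let $\J_R$ be the space of real almost complex structures tamed by some symplectic form with canonical class $K$. We call $J$ \emph{generic} if every simple $J$-holomorphic sphere has $c_1\ge1$. By adjunction, a simple sphere with negative square and $c_1\ge0$ is an embedded $(-1)$-sphere or $(-2)$-sphere.

\begin{lemma}\label{lem:generic}
Generic structures are dense in $\J_R$. A path with generic ends can be perturbed, keeping the ends, so that $J_t$ is generic for all but countably many $t$. For each remaining $t$ there is exactly one simple sphere with $c_1\le0$, which is $R$-invariant and has $c_1=0$.
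\end{lemma}
\begin{proof}
The universal moduli spaces of simple invariant spheres and of simple non-invariant spheres are regular, by perturbing $J$ near an injective point and its conjugate; see \cite[Section 1]{Wel} and \cite[Chapter 3]{MS}. The same holds for pairs of distinct invariant spheres. The index is $c_1-1$ for an invariant sphere and $2c_1-2$ for a non-invariant one. A generic point meets only strata of index at least $0$. A generic path meets only strata of index at least $-1$, and it meets those of index $-1$ in a countable set.
\end{proof}

\begin{lemma}\label{lem:C0}
Let $J_0$ be $\ow$-tame and $\Lambda>0$. Suppose that $J_0$ has no simple sphere with $c_1\le0$, except possibly one $(-2)$-sphere $D$. If $J$ is sufficiently $C^0$-close to $J_0$, then it has no simple sphere with $c_1\le0$ and area at most $\Lambda$, except possibly in the class $D$.
\end{lemma}
\begin{proof}
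Gromov compactness holds for $C^0$-convergent almost complex structures \cite{IS}. A limit of such spheres is a stable $J_0$-curve with $c_1\le0$, so all its nonconstant components cover $D$. Its class is $mD$, and adjunction for the approximating spheres gives $m=1$.
\end{proof}

\begin{lemma}\label{lem:straight}
Let $J\in\J_R$ and let $C$ be an invariant finite union of embedded $J$-spheres. Suppose that at each singular point of $C$, either $J$ is integrable nearby or exactly two branches meet transversally. Then an arbitrarily $C^0$-short path in $\J_R$ keeping these spheres holomorphic joins $J$ to a structure which is integrable near $C$. If $C$ is a single sphere, a neighborhood of $C$ can be made equivariantly biholomorphic to a neighborhood of the zero section of its normal bundle.
\end{lemma}
\begin{proof}
Two $C^0$-close structures $J,J'$ are interpolated by $A(-A^2)^{-1/2}$, where $A=(1-\chi)J+\chi J'$ and $0\le\chi\le1$. This preserves common complex lines. It also preserves reality if $\chi$ is invariant.

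At a double point where $J$ is not yet integrable, choose equivariant coordinates in which the branches are holomorphically parametrized coordinate axes. The standard structure agrees with $J$ at the origin, and we interpolate in a small ball. Next, give the normal bundles of the spheres holomorphic structures. Choose tubular neighborhood maps which are holomorphic near the singular points and have complex linear differential along the zero section. All this can be done equivariantly. The transported integrable structures agree with $J$ along $C$ and near its singular points, and we interpolate in a thin neighborhood of $C$. Interpolation with constant $\chi$ gives the path.
\end{proof}

\subsection{The tame cone}
The \emph{tame inflation lemma} \cite{McD01,Buse,CPP} states the following. If $\ow$ tames $J$ and $Z$ is an embedded connected $J$-curve, then $[\ow]+tZ$ contains a symplectic form taming $J$ for every $t\ge0$ with $([\ow]+tZ)\cdot Z>0$.

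\begin{proposition}\label{prop:cone}
Let $a\in\PP$ and let $J$ be tame. Suppose that every simple $J$-sphere of negative square is a $(-1)$-sphere, except possibly one $(-2)$-sphere $D$ with $a\cdot D>0$. Then $J$ is tamed by a symplectic form in the class $a$. If $J$ is real and $\sigma a=a$, this form can be chosen real.
\end{proposition}
\begin{proof}
If there is no sphere $D$, the conditions involving it are to be ignored.

\step{1}{Every fiber or line class $A$ with $A\cdot D\ge0$ is represented by an embedded $J$-sphere.}
By (F1) and the light cone lemma, $A$ pairs non-negatively with every simple $J$-sphere. There are only countably many spheres of negative square. Choose a point $p$ on none of them.

If $A$ is a fiber class, take a stable curve in this class through $p$. All its components are orthogonal to $A$. The simple sphere $B$ underlying a component through $p$ has $B^2\ge0$, so it is a multiple of $A$. By adjunction, $B=A$ and $B$ is embedded.

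If $A=H$ is a line class, extend it to a standard basis. At most one simple sphere in each class $H-E_i$ passes through $p$. Choose $q$ off these spheres and off the negative ones, and take a stable curve through $p$ and $q$. One component $B$ has $H\cdot B=1$. The others are orthogonal to $H$, hence negative. So $B$ passes through $p$ and $q$, and $B^2\ge0$. This leaves $B=H$ or $B=H\pm E_i$. Adjunction excludes $H+E_i$, and the choice of $q$ excludes $H-E_i$. Thus $B=H$, and $B$ is embedded.

\step{2}{Duality.}
Let $\mathcal K$ be the open convex cone of classes of forms taming $J$. The set $\{a\in\PP\mid a\cdot D>0\}$ is open, so it suffices to show that it lies in the closure of $\mathcal K$. We thus take $T$ non-negative on $\mathcal K$ and prove that $T\cdot a\ge0$.

By inflation, $T\cdot A\ge0$ for the classes of Step 1. Suppose that $T\cdot D\ge0$. A fiber or line class with $A\cdot D<0$ equals $s_DA+|A\cdot D|D$, and Step 1 applies to $s_DA$. So $T$ is non-negative on all fiber and line classes, and Lemma \ref{lem:dual} gives $T\cdot a\ge0$.

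If $T\cdot D<0$, put $T'=T+\frac12(T\cdot D)D$. For $b\in\mathcal K$, inflation along $D$ gives
\[
T'\cdot b=T\cdot\big(b+\tfrac12(b\cdot D)D\big)\ge0.
\]
Since $T'\cdot D=0$, the previous case yields $T\cdot a\ge T'\cdot a\ge0$.

Finally, if $\eta$ tames a real $J$, then so does $\frac12(\eta-R^*\eta)$.
\end{proof}

\subsection{The flop of a real $(-2)$-sphere}
Fix a $\sigma$-invariant class $a\in\PP$. If $J\in\J_R$ is tamed by a form in the class $a$, then the real taming forms in this class make up a nonempty convex set. By the equivariant Moser argument they define a single isomorphism class of triples, which we denote by $[J]_a$. It is locally constant on the open set of those $J$ for which it is defined. By Proposition \ref{prop:cone}, this set contains all generic $J$.

\begin{proposition}\label{prop:flop}
Suppose that $J_0\in\J_R$ has exactly one simple sphere $D$ with $c_1\le0$, and that $D$ is a $(-2)$-sphere with $a\cdot D\le0$. Then $[J]_a$ is the same for all generic $J\in\J_R$ near $J_0$.
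\end{proposition}
\begin{proof}
By uniqueness, $D$ is invariant. Let $\eta$ be a real form taming $J_0$. If $a\cdot D<0$, Proposition \ref{prop:cone} also gives a real form $\eta^*$ in the class $s_Da$ taming $J_0$.

The hyperplanes orthogonal to integral classes of square $-2$ are locally finite in the cone of classes of positive square. Hence only finitely many classes $B$ with $B^2=-2$ satisfy $a\cdot B\le0<[\eta]\cdot B$. Let $\Lambda$ bound their $\eta$-areas. Choose a $C^0$-open neighborhood $\V\subset\J_R$ of $J_0$ on which Lemma \ref{lem:C0} holds for $\eta$ and $\Lambda$. We also require that all its elements are tamed by $\eta$, and by $\eta^*$ if this is defined. Let $\W\subset\V$ consist of the structures having a sphere in the class $D$.

\step{1}{The class $[J]_a$ is constant on the generic elements of each path component of $\V\setminus\W$.}
By the choice of $\V$, a stable curve in the class $D$ is an embedded sphere. So $\W$ is closed in $\V$. Perturb a path in $\V\setminus\W$ as in Lemma \ref{lem:generic}. Any $(-2)$-sphere $B$ along it satisfies $a\cdot B>0$, by the choice of $\Lambda$. Proposition \ref{prop:cone} shows that $[J]_a$ is defined along the whole path.

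\step{2}{The set $\W$ is a hypersurface in $\V$.}
Here we use structures of class $C^\ell$; paths in $\V\setminus\W$ can be smoothed afterwards. A sphere in the class $D$ is unique, hence invariant. The universal moduli space of such spheres projects to $\V$ by an injective proper Fredholm map of index $-1$. Its differential is injective, because a Cauchy--Riemann operator on a line bundle of negative degree has no kernel. The image $\W$ is therefore a closed submanifold of codimension one.

\step{3}{A symmetric path across $\W$.}
Consider the simultaneous resolution of the ordinary double point \cite{Atiyah},
\[
Y=\{(Z,\ell,s)\in\mathfrak{sl}_2(\C)\times\C P^1\times\C\mid Z|_\ell=s\cdot\id\}.
\]
This is the total space of $\OO(-1)\oplus\OO(-1)$, and $s$ is a submersion. The fiber $Y_0$ is $\OO(-2)$. Away from $Z=0$, the fiber $Y_s$ projects isomorphically to $\{\det Z=-s^2\}$. In particular, $Y_s$ and $Y_{-s}$ are canonically isomorphic for $s\ne0$. An antiunitary map $\kappa$ of $\C^2$ with $\kappa^2=\pm1$ defines the real structure $(Z,\ell,s)\mapsto(\kappa Z\kappa^{-1},\kappa\ell,\bar s)$. The two signs give the two real forms of $\OO(-2)\to\C P^1$.

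By Lemma \ref{lem:straight}, we can join $J_0$ within $\W$ to a structure $J_1$ for which a neighborhood $U$ of $D$ is equivariantly biholomorphic to $Y_0\cap\{|Z|\le2r\}$. On the shell $r\le|Z|\le2r$, trivialize the family $\{\det Z=-u\}$ equivariantly for small real $u$. Substitute $u=s^2$ and extend the trivialization inwards. We obtain equivariant diffeomorphisms
\[
\psi_s\colon U\to Y_s\cap\{|Z|\le2r\},\qquad\psi_0=\id,
\]
for small real $s$, such that $Z\circ\psi_s=Z\circ\psi_{-s}$ on the shell.

Let $I_s$ be the pull-back of the complex structure of $Y_s$. Take an invariant cut-off function $\chi$ supported in the interior of $U$ and equal to $1$ near $\{|Z|\le r\}$. Define $J_{1,s}(x)=I_{\chi(x)s}(x)$ on $U$, and $J_{1,s}=J_1$ elsewhere. Fix a small $s>0$. The isomorphism $Y_s\cong Y_{-s}$ induces a diffeomorphism of $U$ which is the identity on the shell. It extends to an equivariant diffeomorphism $\varphi$ of $X$ with
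\[
\varphi_*J_{1,s}=J_{1,-s}.
\]
As $\varphi$ is supported in $U$, it fixes $D^\perp$. So it acts on homology as $\id$ or $s_D$.

The path $J_{1,s}$ is transverse to $\W$ at $s=0$. Otherwise $D$ would deform to first order in the family $Y_s$, giving a nonzero holomorphic section of its normal bundle $\OO(-1)\oplus\OO(-1)$ in $Y$.

\step{4}{Conclusion.}
Push the path from $J_0$ to $J_1$ off $\W$ to either side. This shows that every $J\notin\W$ near $J_0$ lies in the component of $\V\setminus\W$ containing $J_{1,s}$ or in that containing $J_{1,-s}$. Choose a generic $J$ near $J_{1,s}$. Then $\varphi_*J$ is generic and near $J_{1,-s}$. By Step 1 it remains to prove that $[J]_a=[\varphi_*J]_a$.

If $\varphi^*a=a$, then $\varphi$ is the required isomorphism. Otherwise $a\cdot D<0$ and $\varphi^*=s_D$. The form $\eta^*$ tames both $J$ and $\varphi_*J$. Hence $\varphi^*\eta^*$ tames $J$ and $\varphi_*\eta^*$ tames $\varphi_*J$. Both forms lie in the class $a$, so $[J]_a$ and $[\varphi_*J]_a$ are both the class of $(X,\eta^*,R)$.
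\end{proof}

\subsection{Real conic bundles}
\begin{proposition}\label{prop:conic}
Let $F$ be a $\sigma$-invariant fiber class. Then a path of real symplectic forms joins $\ow$ to a K\"ahler form of a real integrable structure $I$, for which $F$ is the fiber of a holomorphic conic bundle.

Suppose in addition that $D$ is an invariant symplectic sphere without fixed points such that
\begin{itemize}
\item $F\cdot D\in\{1,2\}$, and every exceptional class $E$ with $F\cdot E=0$ satisfies $\sigma E=F-E$;
\item for every $\ow$-tame $J$ making $D$ holomorphic, all other simple $J$-spheres have $c_1\ge1$.
\end{itemize}
Then we can arrange that $D$ is symplectic along the path and $I$-holomorphic.
\end{proposition}
\begin{proof}
Choose a real $\ow$-tame $J$ which is generic or, in the second case, makes $D$ holomorphic.

\step{1}{The fibration.}
As in the proof of Proposition \ref{prop:cone}, all components of a stable curve in the class $F$ are orthogonal to $F$. So the curve is an embedded sphere or consists of $(-1)$-spheres. In the latter case $c_1(F)=2$ and $F^2=0$ show that there are two components, meeting transversally once. By (F1) and positivity of intersections, exactly one such curve passes through each point. Finitely many are reducible, and by automatic transversality the others are the fibers of a smooth bundle \cite{McD90}. By Lemma \ref{lem:C0}, or by the hypothesis on $D$, this description survives the changes of $J$ made next.

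If $D$ is present, $R$ exchanges the components of each reducible fiber. Hence the node is a fixed point, and $D$ meets each component transversally once, away from the node. Apply Lemma \ref{lem:straight} to the reducible fibers and $D$. If $F\cdot D=2$, positivity of intersections makes $D$ a branched double cover of the base, so exactly two smooth fibers are tangent to $D$. Apply the lemma again with these two fibers added.

Call the reducible and the tangent fibers \emph{special}. Near them $J$ is integrable. A smooth rational curve of square zero in a complex surface has a product neighborhood. Applying this, after contracting one component in the reducible case, shows that the fibration is holomorphic near each special fiber. We obtain a smooth map $\pi\colon X\to\Sigma$, and $\Sigma$ is a sphere since $X$ is simply connected. Extend the complex structures near the special values to one on $\Sigma$ for which the involution induced by $R$ is antiholomorphic.

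\step{2}{The complex structure.}
Away from the special fibers, the restrictions of $J$ to the fibers make $\pi$ a smooth bundle with structure group $PSL_2(\C)$. Holomorphic structures on this bundle correspond to $(0,1)$-connections, all of which are integrable because the base is a curve. They form an affine space. Those making $D$ holomorphic form an affine subspace. It is locally nonempty, because $D$ is locally the union of at most two disjoint sections. We patch local choices with the given structures near the special fibers, and average under $R$. The result is a real integrable $I$ making $\pi$ and $D$ holomorphic. It agrees with $J$ on $\ker d\pi$ and near the special fibers.

\step{3}{The path of forms.}
We use Thurston's argument. Let $\beta$ be a positive anti-invariant area form on $\Sigma$. Since $\pi^*\beta(v,Jv)\ge0$, the form $\ow+N\pi^*\beta$ tames $J$ for all $N\ge0$. On the compact set of unit vectors with $\ow(v,Iv)\le0$ we have $d\pi(v)\ne0$, so this form also tames $I$ for large $N$. The surface $(X,I)$ is rational and thus has a real K\"ahler form. We join $\ow+N\pi^*\beta$ to it linearly. Every form on the path tames $J$ or $I$, so $D$ stays symplectic.
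\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}
We begin with the deformation result announced in \cite{KS}, for positive forms. The main work is case (c) of Lemma \ref{lem:mmp}.

\begin{lemma}\label{lem:rankone}
Two triples as in Lemma \ref{lem:mmp}(c) with the same $b_2$ are deformation equivalent.
\end{lemma}
\begin{proof}
Rescale so that $[\ow]=-K$. Let $L_0$ be a component of $\Fix R$ which is a sphere if $b_2$ is even and $\R P^2$ if $b_2$ is odd. Put $n=1$ or $n=2$ accordingly.

\step{1}{Cutting along $L_0$.}
Take an equivariant Weinstein neighborhood of $L_0$ and a round metric. Remove a thin disc bundle and collapse its boundary along the geodesic flow. This symplectic cut is a triple $(X',\ow',R')$ containing an invariant symplectic sphere $D$ of square $-2n$, the space of oriented geodesics. The involution acts on $D$ as the antipodal map.

A \emph{framing} of $D$ is a homotopy class of equivariant isomorphisms from its normal bundle to that of this model. The orientation-preserving diffeomorphisms of $S^2$ commuting with the antipodal map form a connected group. An equivariant unitary gauge transformation has the form $\pm e^{ih}$ with $h$ an odd function. So there are at most two framings, and they differ by $-1$. By the equivariant symplectic neighborhood theorem, a framing lets us undo the cut, gluing back a disc bundle whose radius is determined by the area of $D$. This works in families. It therefore suffices to show that the framed quadruple $(X',\ow',R',D)$ is unique up to deformation.

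\step{2}{A conic bundle on $X'$.}
Let $K'$ be the canonical class of $X'$. The cut is made along a rational homology sphere. Hence $b_1(X')=0$ and $b_2(X')=b_2(X)+n-1$, and the invariant subspace is spanned by $K'$ and $D$. On $D^\perp$ we still have $[\ow']=-K'$. As $K'\cdot D=2n-2$ and $D$ has small positive area,
\begin{equation}\label{eq:cut}
[\ow']=-K'-\lambda D,\qquad\text{with $\lambda$ slightly larger than }(n-1)/n.
\end{equation}
It follows that $K'\cdot[\ow']<0$. Such a manifold is rational or ruled \cite{Liu}, so $X'$ is rational. If $D$ is $J$-holomorphic, then \eqref{eq:cut} and positivity of intersections give $c_1(B)>0$ for every other simple $J$-curve $B$.

If $b_2(X')=2$, adjunction and $\ow'(D)>0$ force $X'=S^2\times S^2$ and $D=A_1-nA_2$, where $A_1,A_2$ are the rulings. We take $F=A_2$, so that $F\cdot D=1$.

Otherwise $K'^2=4-2n$, and we take $F=-K'-D$. Then $F^2=0$, $K'\cdot F=-2$, $F\cdot D=2$ and $\ow'(F)>0$. Every exceptional class $E$ has $D\cdot E\le1$. For $n=2$ this follows from \eqref{eq:cut}. For $n=1$ it is the Cauchy--Schwarz inequality in the negative definite space $K'^\perp$, since $(E+K'/2)^2=-3/2$. Thus $F\cdot E\ge0$. Minimizing the positive integer $F\cdot H$ over line classes makes $F$ reduced, and Lemma \ref{lem:reduced} shows that $F=H-E_1$ is a fiber class. If $F\cdot E=0$, then $E+\sigma E$ is invariant and orthogonal to $F$, so it equals $F$.

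In both cases Proposition \ref{prop:conic} applies. We may thus assume that $\pi\colon X'\to\C P^1$ is a real algebraic conic bundle and that $D$ is a real algebraic curve.

\step{3}{The algebraic pairs form a connected family.}
If $D$ is a section, then $X'\setminus D$ is a real affine bundle modeled on a line bundle of degree $2n$, and so it has a real section. Hence $X'$ is the projective completion of the real line bundle of degree $-2n$ over the conic without real points. It is unique, and fiberwise multiplication by $-1$ exchanges the framings.

Let $F\cdot D=2$. There are $2n+4$ singular fibers, all of them real. The sequence
\[
0\to\OO\to\pi_*\OO(D)\to\pi_*\OO_D(D)=\OO(-n)\oplus\OO(-n-1)\to0
\]
splits over $\R$, because the relevant $H^1$ vanishes. The three summands give real sections $z,x,y$ of $D$, $D+nF$ and $D+(n+1)F$. These embed $X'$ as a family of conics in a $\C P^2$-bundle, with $D=\{z=0\}$. On $D$ the section $x$ has no zeros and $y/x$ satisfies a monic quadratic equation. After completing the square, the equation of $X'$ reads
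\[
y^2+\delta x^2+2exz+gz^2=0,
\]
where $\delta,e,g$ are real binary forms of degrees $2$, $n+2$ and $2n+2$. The form $\delta$ is positive definite, since $D$ has no real points. The discriminant $\Delta=\delta g-e^2$ has $2n+4$ simple real roots. Conversely, each such $(\delta,e,g)$ defines a smooth pair $(X',D)$. Let $\mathcal F$ be the space of these triples.

We claim that $\mathcal F$ is connected. The forms $\delta$ make up a convex set. Write
\[
\Delta=c\prod_{j=1}^{2n+4}(t_0\sin\theta_j-t_1\cos\theta_j),\qquad\theta_1<\dots<\theta_{2n+4}<\theta_1+\pi.
\]
Moving $(\theta_1,\dots,\theta_{2n+4})$ to $(\theta_2,\dots,\theta_{2n+4},\theta_1+\pi)$ joins $\Delta$ to $-\Delta$. So the space of discriminants is connected. Given $(\delta,\Delta)$ and a zero $\zeta\in\C^2\setminus0$ of $\delta$, the only condition on $e$ is $e(\zeta)^2=-\Delta(\zeta)$. It defines two affine spaces, one for each square root. For $\delta=t_0^2+t_1^2$ and $\zeta=(1,i)$, the above move rotates $\Delta(\zeta)$ through the angle $\pi$. Performing it twice gives a loop which exchanges the square roots. This proves the claim.

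The curve $D$ and its normal bundle depend only on $\delta$, so a framing extends continuously over $\mathcal F$. The substitution $z\mapsto-z$ identifies $(\delta,e,g)$ with $(\delta,-e,g)$ and reverses this framing. Hence all framed pairs are deformation equivalent.
\end{proof}

\begin{proposition}\label{prop:deform}
A positive rational surface with an antisymplectic involution is deformation equivalent to a K\"ahler surface with an antiholomorphic involution.
\end{proposition}
\begin{proof}
We use Lemma \ref{lem:mmp} and induction on $b_2$. Case (b) is Proposition \ref{prop:conic}. Each of the four types in case (c) is realized by a real del Pezzo surface \cite[Section 17.3]{DIK}, so Lemma \ref{lem:rankone} applies.

In case (a), a generic real $J$ provides an invariant exceptional sphere or two disjoint conjugate ones. Blowing down equivariantly \cite{Rieser} presents $X$ as the blow-up of a real rational surface $X'$ in an invariant ball or in two conjugate balls. The number $c_1\cdot[\ow]$ increases, so the induction hypothesis applies to $X'$. Shrinking the balls is a deformation of $X$, and small balls can be carried along any deformation of $X'$. Finally, the blow-up of a real K\"ahler surface in small balls is deformation equivalent to its complex blow-up.
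\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $a=[\ow]$. We first prove (ii). Along the given path of forms choose real tame structures $J_t$ as in Lemma \ref{lem:generic}, where $J_0$ is tamed by $\ow$ and $J_1$ by $\ow'$. The generic times are dense. Every $t$ has a neighborhood in which $[J_{t'}]_a$ is the same for all generic times $t'$. Indeed, this is Proposition \ref{prop:flop} if $J_t$ has a $(-2)$-sphere $D$ with $a\cdot D\le0$, and it follows from Proposition \ref{prop:cone} otherwise. Hence $[J_0]_a=[J_1]_a$, which is (ii).

For (i), Proposition \ref{prop:deform} joins $\ow$ to a K\"ahler form of a real rational complex structure $I$. Since $H^2(X,TX)=0$, the Kuranishi family $(I_s)_{s\in S}$ of $I$ has a ball in $H^1(X,TX)$ as its base. We construct it with an invariant metric. Then $R$ acts antilinearly on $S$, and $I_s$ is real for real $s$.

For each integral class $B\ne0$ with $a\cdot B\le0$, the set $S_B$ of parameters for which $B$ is effective is closed and analytic. We claim that $S_B\ne S$. Every rational complex surface has arbitrarily small deformations which are $\C P^1\times\C P^1$ or blow-ups of $\C P^2$ in very general points. On these, every rational curve of negative square is a $(-1)$-curve \cite{dF}. By Proposition \ref{prop:cone}, the class $a$ is then positive on all curves, which proves the claim.

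The real locus of $S$ is maximally totally real. By Baire's theorem it contains a point $s$ near $0$ outside all $S_B$. If $b_2\le9$, then $-K\in\PP$, and we also avoid the corresponding sets for $-K$. By the Nakai--Moishezon criterion, $a$ is a K\"ahler class for $I_s$, and so is $-K$ if $b_2\le9$. Averaging gives a real K\"ahler form $\ow'$ in the class $a$, and it is joined to $\ow$ by real symplectic forms. By (ii), $f^*\ow'=\ow$ for an equivariant $f$. The structure $f^*I_s$ is as required.
\end{proof}

\section{Proofs of Theorems A--D}\label{sec:appl}
\subsection{Unknottedness}
\begin{lemma}\label{lem:quintic}
Let $Y_0,Y_1$ be real del Pezzo surfaces of degree $d\ge5$ with real points. Every isometry $H_2(Y_0;\Z)\to H_2(Y_1;\Z)$ respecting $K$ and $\sigma$ is induced by a real isomorphism.
\end{lemma}
\begin{proof}
Real points are Zariski dense. Blow up $d-5$ general real points on each surface and extend the isometry. There is only one complex del Pezzo surface of degree five, and its automorphism group $S_5$ maps isomorphically onto the group of isometries fixing $K$. So the extended isometry is induced by a unique biholomorphism $f$. It is also induced by $R_1fR_0$, hence $f$ is real. As $f$ matches the new exceptional curves, it descends.
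\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For these manifolds $\Symp_h$ is connected for every symplectic form \cite{Gromov,AM,LLW}, so it equals the Hamiltonian group. By the Main Theorem, each antisymplectic involution is a real structure on a del Pezzo surface with K\"ahler form $\ow$. A homologically trivial real isomorphism between two such surfaces can be made symplectic by the equivariant Moser argument. Thus Lemma \ref{lem:quintic} proves (ii).

For (i), recall that $L=\Fix R$ satisfies
\begin{equation}\label{eq:wu}
[L]\cdot x\equiv x\cdot\sigma x\pmod2.
\end{equation}
The isometries fixing $K$ form a Weyl group. It is trivial for $\C P^2$ and $X_1$, of type $A_1$ for $S^2\times S^2$ and $X_2$, of type $A_2\times A_1$ for $X_3$, and of type $A_4$ for $X_4$. So $\sigma$ is a product of reflections in at most two orthogonal roots $D_i$, and \eqref{eq:wu} gives $[L]\equiv K+\sum D_i$. The sum $\sum D_i$ mod 2 determines $\sigma$, except that double transpositions in $S_5$ with the same support have the same sum. Apart from this case, (i) follows from (ii).

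In the remaining case both involutions permute the classes $E_1,\dots,E_4$ of one standard basis without fixing any. Blowing these down gives two real structures on $\C P^2$, each with an ordered packing by four balls disjoint from the fixed point set. By (ii), we may assume that both fixed point sets are the standard $\R P^2$. The space of ball packings with given sizes in its complement is connected \cite[Theorem 1.1]{BLW}. Hence an element of $\Symp_h$ carries one Lagrangian to the other.

For (iii), the relation $K+\sum D_i\equiv0$ leaves only $S^2\times S^2$ with $\sigma=\id$, and $X_3$ with $\sigma$ the reflection in $H-E_1-E_2-E_3$. In the first case $R$ is a product of two real structures on $\C P^1$, each a reflection or the antipodal map. In the second case, contracting $E_3$ and $\sigma E_3$ presents $R$ as the blow-up of such a product in a conjugate pair not lying on a ruling. The homologically trivial real automorphisms act transitively on such ordered pairs. Three of the four products have no fixed points. They are inequivalent, because a factor is a reflection or antipodal according as the pull-back of its $\OO(1)$ has an antilinear lift of $R$ with square $+1$ or $-1$. On a simply connected manifold no line bundle has lifts of both kinds.
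\end{proof}

The table in the introduction follows by counting the elements of order at most two in these Weyl groups. Each is realized with fixed points by composing the standard conjugation with a real automorphism, which can be taken toric for $X\ne X_4$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Real del Pezzo surfaces of the same degree with homeomorphic nonempty real parts are deformation equivalent \cite[Theorem 17.3]{DIK}. A deformation equivalence preserves $c_1$, so (i) follows from the Main Theorem.

For (ii), blow down as long as case (a) of Lemma \ref{lem:mmp} holds, using the same classes for both involutions. The fixed point sets stay connected. If we end in case (c), then $b_2\le2$. If we end in case (b), every singular fiber of the conic bundle is real with conjugate components, since (a) fails. The real fibers then alternate between empty and nonempty. So there are $2m$ singular fibers, and for $m>0$ the real part consists of $m$ spheres. Hence $m\le1$ and $b_2\le4$.

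By the Main Theorem and Lemma \ref{lem:quintic}, the two blow-downs are isomorphic, compatibly with the identification of their homology. Since the fixed point set and its complement are connected, the positions of small balls do not affect the deformation class of a blow-up. We obtain a homologically trivial deformation equivalence between the two involutions, and part (ii) of the Main Theorem applies.
\end{proof}

\subsection{Knottedness in degree at most four}
Let $X=X_k$ with $5\le k\le8$ and $[\ow]=c_1$; this form is unique up to symplectomorphism \cite{McD98}. Let $\J$ be the space of $\ow$-tame structures and $\J(R)$ the subspace of real ones. Both are contractible. Exceptional classes have the minimal area $1$. So for every $J\in\J$ they are represented by unique embedded spheres, depending continuously on $J$.

Let $\mathcal C$ be the smooth irreducible variety of ordered configurations in general position of $k$ points in $\C P^2$, or of $k-1$ points in $\C P^1\times\C P^1$. The blow-ups carry K\"ahler forms in the class $c_1$. By Moser's argument, a loop in $\mathcal C$ yields a \emph{monodromy} $\varphi\in\Symp_h$ and a path in $\J$ from some $I$ to $\varphi_*I$ running through the surfaces of the loop.

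\begin{proof}[Proof of Theorem \ref{thm:C}(i)]
The $J$-spheres in the classes $E_1,\dots,E_4$ meet the one in the class $2H-E_1-\dots-E_5$ in four distinct points. Let $f(J)\in\C\setminus\{0,1\}$ be their cross-ratio. Define $f'(J)$ in the same way from the images of these five classes under $\sigma$. Both functions are invariant under $\Symp_h$ and restrict to regular functions on $\mathcal C$. As $f$ is not constant on $\mathcal C$, at least one of $ff'$ and $(1-f)(1-f')$ is not constant there. Call it $g$, and fix a continuous logarithm of $g$ on $\J$. Then
\[
\log g(\varphi_*J)-\log g(J)=2\pi i\,\theta(\varphi)
\]
defines a homomorphism $\theta\colon\Symp_h\to\Z$. It is nonzero. Indeed, $g$ has a zero or a pole along a boundary divisor of a smooth compactification of $\mathcal C$, so it winds along some loop.

Let $R'$ be any antisymplectic involution with $-R'_*=\sigma$. On $\J(R')$ we have $f'=\bar f$, and hence $g>0$. So the imaginary part of $\log g$ is a constant $2\pi\nu(R')$ on $\J(R')$. We have $\nu(\varphi R'\varphi^{-1})=\nu(R')+\theta(\varphi)$, and $\theta$ vanishes on the Hamiltonian group by continuity. Thus $\nu$ is an invariant of Hamiltonian classes which takes infinitely many values on the conjugates of $R$.
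\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(ii)]
Start with $\C P^1\times\C P^1$ and its standard conjugation. Blow up general points $p_1,p_2,\bar p_1,\bar p_2$, a third conjugate pair if $k\ge7$, and one real point if $k$ is even. This gives a real del Pezzo surface $(X,I,R)$ whose real part $L$ is as in the statement. Let $F$ be the fiber class of the first projection, and let $E_1,\dots,E_4$ now denote the classes over the first four points. Put $\mathcal S=\{E_i,F-E_i\mid i\le4\}$. Every $E\in\mathcal S$ satisfies $E\cdot\sigma E=0$.

\step{1}{An invariant.}
As in Proposition \ref{prop:conic}, for every $J\in\J$ exactly one curve in the class $F$ passes through each point. Fix an exceptional class having intersection number one with $F$. Intersecting with its $J$-sphere defines a map $\pi_J$ from $X$ to that sphere. By Gromov compactness, $\pi_J(x)$ is continuous in $(J,x)$. The spheres in $\mathcal S$ form the fibers over four points $b_1,\dots,b_4$. Since $\J$ is contractible, we may identify all these marked spheres with a fixed one. This gives a homomorphism $\rho$ from $\Symp_h$ to the pure mapping class group of $(S^2,b_1,\dots,b_4)$. It is onto, because loops in $\mathcal C$ realize all pure braids of the $b_i$.

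Call $J$ \emph{admissible} if the spheres in $\mathcal S$ miss $L$. Then $\pi_J$ maps $\pi_1(L)$ to a subgroup of $\pi_1(S^2\setminus\{b_i\})$, whose conjugacy class $\Gamma(J)$ is locally constant. Suppose that $J$ is real for a $\Symp_h$-conjugate of $R$ with fixed point set $L$. Then $J$ is admissible, because each sphere in $\mathcal S$ is disjoint from its conjugate. The group $\Gamma(I)$ is generated by the real circle of the base, which has two of the $b_i$ on each side. Its orbit under the pure mapping class group is infinite. It therefore suffices to show that $\rho(\varphi)$ fixes $\Gamma(I)$ whenever $\varphi\in\Symp_h$ and $\varphi(L)$ is Hamiltonian isotopic to $L$.

\step{2}{Neck-stretching.}
Composing with a Hamiltonian diffeomorphism, we may assume that $\varphi(L)=L$. By the equivariant Weinstein theorem, $R$ and $R'=\varphi R\varphi^{-1}$ are conjugate near $L$ by a symplectic germ fixing $L$ pointwise. Rescaling the cotangent fibers joins this germ to the identity by a Hamiltonian isotopy fixing $L$. So we may also assume that $R=R'$ near $L$.

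Give $L$ a flat or hyperbolic metric. Choose a path $J_t$ from $\J(R)$ to $\J(R')$ which is constant near $L$, and stretch the neck there by real structures as in \cite[Section 2.3]{Kim}. We obtain paths $J_t^\tau$ from $\J(R)$ to $\J(R')$. We claim that they are admissible for large $\tau$. Granting this, $\Gamma(I)=\Gamma(\varphi_*I)=\rho(\varphi)\Gamma(I)$, as required.

If the claim fails, SFT compactness \cite{BEHWZ} gives a building of genus zero in a class $E\in\mathcal S$ with a component in $T^*L$. No closed geodesic is contractible, so all planes of the building lie in $X\setminus L$, and there are at least two of them. Every component in $X\setminus L$ compactifies to a surface with boundary on $L$. By doubling \cite[Lemma 2.1]{Kim}, its Maslov index is twice its area. The total area is $1$. Hence the top level consists of two planes of Maslov index $1$, and the rest of the building is a chain of cylinders.

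For the torus this is impossible, as Maslov indices are even. In the hyperbolic case the planes are asymptotic to the two orientations of one closed geodesic $\gamma$, with $w_1(\gamma)=1$. Every map $T^2\to L$ has even degree, so all cylinders in $T^*L$ with these ends have the same intersection number with $L$ mod 2. Pushing the cylinder $\{(\gamma(t),s\dot\gamma(t))\}$ in the direction conormal to $\gamma$ shows that this number is $w_1(\gamma)$. Thus $E\cdot[L]$ is odd, contradicting \eqref{eq:wu}.
\end{proof}

\subsection{The positivity hypothesis}
\begin{proof}[Proof of Theorem \ref{thm:D}]
We construct two real K\"ahler surfaces and distinguish them by the position of a real elliptic curve.

\step{1}{The examples.}
Let $Y$ be the blow-up of the real quadric with real part $S^2$ in four very general conjugate pairs. We choose them so that the unique anticanonical curve $C$ is smooth and has real points. Put $c=[C]$. Then $c^2=0$, the normal bundle of $C$ is not torsion, and $c\cdot B\ge1$ for every irreducible curve $B\ne C$. Let $e,\bar e$ be the exceptional curves over one of the pairs, and put $A=e+\bar e+Nc$ for an integer $N\ge30$. Then $A\cdot c=2$ and $A^2=4N-2$, while $A\cdot B\ge N-1$ for $B\ne C$.

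Let $X\cong X_{11}$ be the blow-up of $Y$ in two real points $p_1,p_2\notin C$, and put
\[
a=A-2E_1-2E_2,\qquad\text{so that}\quad a^2=4N-10,\quad c_1\cdot a=-2.
\]
For an irreducible curve $B\ne C$ in $Y$, let $m$ be the larger of its multiplicities at $p_1$ and $p_2$. Its proper transform has area at least $A\cdot B-4m$. If $m\le1$, this exceeds $2$. If $m\ge2$, adjunction gives $B^2\ge m(m-1)-1\ge m^2/4$. The Hodge index theorem then gives $A\cdot B>5m$, and the area again exceeds $2$. So $a$ is ample, and $C,E_1,E_2$ are the only irreducible curves of area at most $2$. We equip $X$ with a real K\"ahler form $\ow$ in the class $a$.

In the first example, $p_1$ and $p_2$ are joined by an arc in $S^2$ missing $C$. In the second, they are joined by an arc crossing $C$ once. Moving $p_2$ gives a deformation equivalence between the examples which preserves $a$.

\step{2}{An invariant.}
The $\sigma$-invariant integral classes are generated by the hyperplane class of the quadric, the sums of the four conjugate exceptional pairs, and $E_1,E_2$. All of them have even area. So for any real $\ow$-tame $J$, an invariant holomorphic cycle of area $2$ is either reduced and irreducible, or of the form $B+R(B)$ with $B$ not invariant. In the second case its Chern number is even.

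An invariant exceptional class of area $2$ is therefore represented by an invariant embedded sphere for every real $J$, as one sees by approximating $J$ by generic structures. By Step 1, the only such classes are $E_1$ and $E_2$. The complement of their $J$-spheres in $\Fix R$ is an annulus $L_J$, varying continuously with $J$.

Let $J_t$ be a generic path of real $\ow$-tame structures. Let $\mathcal M$ be the space of pairs $(t,C')$, where $C'$ is an invariant irreducible $J_t$-curve in the class $c$. By adjunction, $C'$ is an embedded torus, a rational curve with one node, or a rational curve with one cusp. It misses the spheres $E_j$, because $c\cdot E_j=0$. The space $\mathcal M$ is compact. Indeed, a limit $B+R(B)$ would consist of two simple spheres with $c_1=0$, which Lemma \ref{lem:generic} excludes.

The three types of curves have real index $0$, $-1$ and $-2$. So for a generic path the tori form a 1-manifold, there are finitely many nodal curves, each regular in the family, and there are no cusps. Tori converging to a nodal curve must pinch a circle onto the node, since they are embedded. By the gluing theorem for real curves (see \cite{GZ}), a neighborhood of a nodal curve in $\mathcal M$ is an interval, parametrized by the real smoothing parameter with both its signs. Thus $\mathcal M$ is a compact 1-manifold whose boundary lies over $t=0,1$. The real parts of its curves sweep out a homology mod 2. Hence
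\[
\sum_{C'}[C'\cap\Fix R]\in H_1(L_J;\Z_2)=\Z_2,
\]
summed over the invariant $J$-curves in the class $c$, does not depend on the regular structure $J$.

\step{3}{Conclusion.}
An isomorphism between the examples would preserve $K$ and $\{E_1,E_2\}$. It would hence preserve $c=-K+E_1+E_2$ and the invariant of Step 2. For the K\"ahler structure, $C$ is the only curve in the class $c$. It is regular, because its normal bundle is nontrivial of degree zero. So the invariant is $0$ in the first example and $1$ in the second.
\end{proof}

\end{document}
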